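# A polylogarithmic strong approximation for the one-dimensional symmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peligrad and Sethuraman proved that, in equilibrium, the rescaled current and tagged particle of one-dimensional symmetric simple exclusion converge in law to fractional Brownian motion of index $1/4$. We construct a coupling in which each process stays within a power of $\log t$ of a fractional Brownian motion for all large times. For the current, an error of order $\log t$ is unavoidable. The result follows from a Komlós–Major–Tusnády type theorem for the whole space-time height function, which also holds out of equilibrium.

## 1. Introduction

Let $\eta_t\in\{0,1\}^{\mathbb Z}$ be the process in which the contents of $x$ and $x+1$ are exchanged at rate $1/2$. We call $\{x,x+1\}$ *bond $x$*. Let $J_x(t)$ be the net current across bond $x$ up to time $t$, and put $J=J_0$. Let $X(t)$ be the position of the particle that is initially the first to the left of $1/2$. Define the height function by
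$$h(0,0)=0,\qquad h(0,x-1)-h(0,x)=\eta_0(x),\qquad h(t,x)=h(0,x)+J_x(t).$$
Then
$$h(t,x-1)-h(t,x)=\eta_t(x),\qquad h(t,0)=J(t),\qquad h(t,X(t))=0. \tag{1.1}$$
For $0<\rho<1$, let $\nu_\rho$ be the Bernoulli product measure, and put
$$\chi=\rho(1-\rho),\qquad \sigma_J^2=\sqrt{2/\pi}\,\chi,\qquad \sigma_X=\sigma_J/\rho .$$
"fBM" means standard fractional Brownian motion of Hurst index $1/4$.

### Previous results

Under $\nu_\rho$, the central limit theorems for $t^{-1/4}X(t)$ and $t^{-1/4}J(t)$ are due to Arratia [3], Rost–Vares [19] and De Masi–Ferrari [7]. Peligrad and Sethuraman [18] proved that $n^{-1/4}J(n\,\cdot)/\sigma_J$ and $n^{-1/4}X(n\,\cdot)/\sigma_X$ converge in law to fBM in the uniform topology, without a rate. Jara and Landim [11] obtained finite-dimensional limits out of equilibrium. Xue and Zhao [21] proved sample path moderate deviation principles.

Two kinds of quantitative results are known.

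- Vandenberg-Rodes [20] proved a Berry–Esseen bound for the current at a single time.
- Gess and Konarovskyi [9, 10] bounded the weak error for smooth functionals of the density fluctuations on a torus of size $n$. In [10] the functional may depend on the whole path, viewed in a negative Sobolev space. They treat all dimensions, and their rate in dimension one is $n^{-1/2}$.

To my knowledge, no almost sure invariance principle, and no rate in the uniform norm, was known for $J$, $X$ or $h$.

### New results

Throughout, $a$ denotes an absolute constant that may change from line to line.

**Theorem 1.** *The process started from $\nu_\rho$ can be coupled with two fBMs $B,B'$ so that, for all $T\ge2$,*
$$\mathbb P\Big(\sup_{t\le T}\big(|J(t)-\sigma_JB(t)|+|X(t)-\sigma_XB'(t)|\big)>(\log T)^a\Big)\le \frac{C(\rho)}T .$$
*In particular, both errors are almost surely $O((\log t)^a)$.*

Thus the theorem of [18] holds with rate $n^{-1/4}(\log n)^a$ in the uniform norm. The power $n^{-1/4}$ is optimal because $J$ and $X$ are integer-valued. Large-time almost sure results for fBM, such as the law of the iterated logarithm, transfer to $J$ and $X$.

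For the general theorem, assume only that the $\eta_0(x)$ are independent and that, for some $K\in\mathbb N$ and $\delta>0$,
$$\delta\le\sum_{y=x+1}^{x+K}\mathbb E\eta_0(y)\le K-\delta\qquad\text{for all }x. \tag{1.2}$$
This allows every density profile bounded away from $0$ and $1$, with no smoothness. It also allows every deterministic configuration whose runs of zeros and ones have bounded length.

Let $\Delta$ be the discrete Laplacian and $P_t(x)$ the kernel of $e^{t\Delta/2}$. Put
$$\kappa(t,x)=\tfrac12\mathbb P\big(\eta_t(x)\ne\eta_t(x+1)\big),\qquad \mathcal H=L^2\big([0,\infty)\times\mathbb Z,\ \kappa\,dt\big),$$
$$g_{t,x}(s,y)=P_{t-s}(x-y)1_{s\le t}.$$
If $W$ is an isonormal Gaussian process on $\mathcal H$, then $G(t,x)=W(g_{t,x})$ solves the lattice Edwards–Wilkinson equation with noise variance $\kappa$ and zero initial data.

**Theorem 2.** *Under (1.2), the process can be coupled with such a $W$, independent of $\eta_0$, so that for all $T\ge 2$,*
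$$\mathbb P\Big(\sup_{t\le T,\ |x|\le T}\big|h(t,x)-(P_t*h(0,\cdot))(x)-G(t,x)\big|>(\log T)^a\Big)\le \frac{C(K,\delta)}T .$$

The last theorem shows that a logarithmic error is necessary, and that Theorem 1 needs two different fBMs.

**Theorem 3.** *Start from $\nu_\rho$.*

*(i) There is $c(\rho)>0$ such that, in every coupling with an fBM $B$, almost surely $\sup_{t\le T}|J(t)-\sigma_JB(t)|\ge c\log T$ for all large $T$.*

*(ii) $t^{-1/8}(\rho X(t)-J(t))$ converges in law to $(\chi\sigma_X|N_1|)^{1/2}N_2$, where $N_1,N_2$ are independent standard normal variables.*

We do not determine the best value of $a$.

### Method

We expand the martingale noise in space-time wavelets and move its coefficients continuously to Gaussian ones, at a speed that depends on the scale. The cost is controlled by a score function, as in Otto–Villani [17], Ledoux–Nourdin–Peccati [13] and Bonis [4]. For random walks, Chatterjee [6] obtained strong embeddings by Stein's method.

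To estimate the score we use an exact symmetry: two stirring paths can be exchanged between consecutive encounters. We then average over the stirring moves that the exclusion process does not see.

## 2. Tools

Constants $C,c>0$ depend only on $K,\delta$.

**Stirring.** Put independent rate-one Poisson processes of *marks* on the bonds, and give each mark a fair coin. Every site initially holds a *label*, whose *colour* is $\eta_0(x)$. At a mark, the two labels on the bond are exchanged if the coin shows heads. The colours then evolve as $\eta_t$, and each label performs a simple random walk.

By (1.1),
$$M(dt,y)=dh(t,y)-\tfrac12\Delta h(t,y)\,dt$$
defines orthogonal martingales. Writing $M(f)=\sum_y\int f(t,y)M(dt,y)$, we have
$$\mathbb EM(f)^2=\|f\|_{\mathcal H}^2,\qquad h(t,x)=(P_t*h(0,\cdot))(x)+M(g_{t,x}). \tag{2.1}$$

We use four known results.

**(T1) Concentration.** The law of $\eta_t$ is strongly Rayleigh [5]. Hence, by [22, Theorem 3.2], if $f$ depends on $n$ sites and is 1-Lipschitz for the Hamming distance,
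$$\mathbb P(|f(\eta_t)-\mathbb Ef(\eta_t)|>z)\le5e^{-z^2/(48n)}.$$

**(T2) Freedman's inequality** [8]. Let $N$ be a finite-variation martingale with $N_0=0$. Say that $N$ is *controlled by* a predictable $\theta(t,y)\ge0$ if it jumps only at marks, and by at most $\theta(t,y)$ at a mark $(t,y)$. Then, for a stopping time $\tau$, $\beta>0$ and $z\ge1$,
$$\mathbb P\Big(\sup_{t\le\tau}|N_t|>z\beta,\ \ \sup_{t\le\tau,\,y}\theta\le\beta,\ \ \int_0^\tau\sum_y\theta^2dt\le\beta^2\Big)\le2e^{-z/4}.$$
(Apply the usual inequality to $\int1\{\sup_y\theta(t,y)\le\beta\}\,dN_t$.)

**(T3) Hypercontractivity** [16]. Let $Z$ be a standard Gaussian vector and put $\mathcal R_v=e^{v\cdot Z-|v|^2/2}-1-v\cdot Z$. For a finitely supported measure $\nu$ and $p\ge2$,
$$\Big\|\int\mathcal R_v\,\nu(dv)\Big\|_p^2\le\iint\big(e^{(p-1)v\cdot v'}-1-(p-1)v\cdot v'\big)\,\nu(dv)\nu(dv').$$
Indeed, the Ornstein–Uhlenbeck operator with correlation $(p-1)^{-1/2}$ is a contraction from $L^2$ to $L^p$, and it maps $\mathcal R_{\sqrt{p-1}\,v}$ to $\mathcal R_v$.

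**(T4) Superposition** [2, Theorem 8.2.1]. Let $(\mu_r)_{0\le r\le R}$ be a weakly continuous family of probability measures on $\mathbb R^d$. Suppose $\partial_r\mu_r+\operatorname{div}(V_r\mu_r)=0$ and $\iint|V_r|^2d\mu_r\,dr<\infty$. Then there is a random absolutely continuous path $\gamma$ with $\gamma_r\sim\mu_r$ for all $r$ and $\dot\gamma_r=V_r(\gamma_r)$ for almost every $r$.

Since $\mathbb E\eta_t=P_t*\mathbb E\eta_0$, the inequalities (1.2) hold at all times. So (T1) gives
$$\mathbb P(\eta_t\text{ is constant on a given interval of }n\text{ sites})\le Ce^{-cn}. \tag{2.2}$$
It follows that
$$\int_k^{k+1}\kappa(t,x)\,dt\ge c\qquad\text{for all }k\ge0,\ x\in\mathbb Z. \tag{2.3}$$
To see this, note that at time $k$ a bounded interval around $x$ contains both colours with probability at least $1/2$. With conditional probability at least $c$, stirring then brings different colours to $x,x+1$ by time $k+\frac12$ and leaves them there until time $k+1$.

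## 3. Reduction of Theorem 2 to a score estimate

### Wavelets

We use a weighted version of Alpert's construction [1]. For $\ell\in\{1,2,4,\dots\}$, an *$\ell$-box* is a set
$$[k\ell^2,(k+1)\ell^2)\times\{j\ell,\dots,(j+1)\ell-1\}.$$
A function is *$\ell$-elementary* if it is supported on one $\ell$-box and is constant in time and affine in space there. By (2.3), such a function satisfies $\|f\|_\infty\le C\ell^{-3/2}\|f\|_{\mathcal H}$.

Let $\mathcal V_\ell\subset\mathcal H$ be the closed span of the $\ell$-elementary functions. These spaces decrease in $\ell$, and the last bound shows that their intersection is $\{0\}$. Choose an orthonormal basis of each $\mathcal V_{\ell/2}\ominus\mathcal V_\ell$, box by box. This gives an orthonormal basis $(\varphi_i)$ of $\mathcal V_1$, with scales $L_i\ge2$, such that:

- $\varphi_i$ is supported on one $L_i$-box, and each box has at most 16 basis functions of its own scale;
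- $\varphi_i$ is a sum of eight $(L_i/2)$-elementary functions and is orthogonal to $\mathcal V_{L_i}$;
- $\|\varphi_i\|_\infty\le CL_i^{-3/2}$.

Put $Y_i=M(\varphi_i)$. By (T2), $\|Y_i\|_p\le Cp$.

### The score estimate

Fix a finite index set $I$, and let $Z=(Z_j)_{j\in I}$ be an independent standard Gaussian vector. For $r>0$ and $j\in I$, put
$$\alpha_j=\frac\pi2\min\Big(\frac r{L_j},1\Big),\qquad Y^r_j=Y_j\cos\alpha_j+Z_j\sin\alpha_j,\qquad b_j=\cot\alpha_j\le\frac{L_j}r\,1_{L_j>r}.$$

**Proposition 4.** *For $i\in I$, $0<r<L_i$ and $p\ge2$,*
$$\big\|\mathbb E[Y_i-b_iZ_i\mid Y^r,\eta_0]\big\|_p\le C(p+\log L_i)^a\min\Big(\frac{L_i}r,\frac{L_i^{3/2}}{r^2}\Big).$$
*The constants do not depend on $I$.*

We prove this in Sections 4 and 5.

### Proof of Theorem 2

Let $\mu_r$ be the law of $(\eta_0|_{[-n,n]},Y^r)$ for $0\le r\le R=\max_{j\in I}L_j$. It solves the continuity equation whose velocity is the conditional expectation of the $r$-derivative given the current position. The $\eta_0$-coordinates have zero velocity. For $r<L_i$,
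$$\partial_rY_i^r=-\frac{\pi\sin\alpha_i}{2L_i}(Y_i-b_iZ_i),$$
and the derivative vanishes for $r>L_i$.

We have $Y^0=Y$ and $Y^R=Z$. Hence (T4) and Proposition 4 couple $(\eta_0|_{[-n,n]},Y)$ with a standard Gaussian vector $Z'$, independent of $\eta_0|_{[-n,n]}$, so that for every $p\ge2$,
$$\|Y_i-Z_i'\|_p\le C(p+\log L_i)^a\int_0^{L_i}\min\Big(\frac1{L_i},\frac1{r\sqrt{L_i}}\Big)dr\le \frac{C(p+\log L_i)^{a+1}}{\sqrt{L_i}}. \tag{3.1}$$

Let $n\to\infty$ and let $I$ increase to the full index set. By tightness in the product topology and Fatou's lemma, a subsequential limit satisfies (3.1) for all $i$ and $p$, with $(Z_i')$ i.i.d. and independent of $\eta_0$. Sample the exclusion process from its conditional law given $(\eta_0,Y)$. Set $W(\varphi_i)=Z_i'$, and define $W$ on $\mathcal V_1^\perp$ using independent noise.

Fix $g=g_{t,x}$. On each $\ell$-box, approximate $g$ first by its time average, and then by an affine function of space. The resulting $L^1(dt\times\text{counting})$ error is at most $\ell^2$ times the integral of $|\partial_sg|+|\Delta g|$ over the box. On the last two time slabs that meet $[0,t]$, approximate by $0$ instead.

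The standard bound $\|\Delta P_u\|_{1}\le C/u$ shows that the total error is at most $C\ell^2\log(2+t)$. Also $\|g\|_{L^1}=t$. Since $\varphi_i\perp\mathcal V_{L_i}$,
$$\sum_{i:L_i=\ell}|\langle g,\varphi_i\rangle_{\mathcal H}|\le C\ell^{-3/2}\min\big(\ell^2\log(2+t),\,t\big). \tag{3.2}$$

Let $\Pi$ be the projection onto $\mathcal V_1$, which takes weighted averages over $1$-boxes. Then $\|g-\Pi g\|_\infty\le1$, and the same estimate gives $\|g-\Pi g\|_{L^1}\le C\log(2+t)$. Write
$$(M-W)(g)=\sum_i\langle g,\varphi_i\rangle_{\mathcal H}(Y_i-Z_i')+(M-W)(g-\Pi g).$$
Apply (3.1) and (3.2) to the sum. Apply (T2) and the Gaussian moment bound to the last term. This gives
$$\|M(g_{t,x})-G(t,x)\|_p\le C(p+\log(2+t))^a. \tag{3.3}$$

It remains to pass from integer times to all times. Over a unit time interval, the oscillation of $M(g_{t,x})$ is at most one plus the number of marks on bond $x$, by (2.1). The oscillation of $G(\cdot,x)$ has $L^p$ norm at most $Cp$, because $G$ is Gaussian and $\|g_{t,x}-g_{t',x}\|^2_{\mathcal H}\le C|t-t'|$ for $|t-t'|\le1$.

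Take $p=3\log T$. Markov's inequality and a union bound over the $O(T^2)$ integer points prove Theorem 2. ∎

## 4. Stirring conditioned on the exclusion process

Fix $i$ and $p$. Write $\varphi=\varphi_i$ and $L=L_i$. Let $\mathfrak B$ be the box of $\varphi$, with lower corner $(t_0,x_0)$. Put
$$\lambda=\lceil\lambda_0+p+\log L\rceil,$$
where $\lambda_0=\lambda_0(K,\delta)$ is large.

In Sections 4 and 5, $x\lesssim y$ means $x\le C\lambda^ay$. An event is *overwhelming* if its complement has probability at most $Ce^{-c\lambda^3}$. An intersection of $e^{C\lambda}$ such events, with uniform constants, is again overwhelming.

Generate the coins as follows. Give each mark two independent fair coins, one *visible* and one *hidden*. Use the visible coin if the colours on the bond differ, and the hidden coin if they agree. The choice depends only on the past, so the coins actually used are still independent and fair.

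Let $\mathcal G_t$ be generated by $\eta_0$ and by the marks and visible coins up to time $t$. Put $\mathcal G=\mathcal G_\infty$. The process $\eta$ is adapted to $(\mathcal G_t)$. Write $\mathsf P,\mathsf E$ for integration over the hidden coins only.

Under $\mathsf P$, a label followed from a given space-time point is a Markov chain. *Two labels of different colours move independently under $\mathsf P$*, since they use disjoint sets of hidden coins.

For $k=1,2,3$, put
$$\mathcal W_k=[t_0,t_0+ke^{5\lambda}]\times[x_0-ke^{6\lambda},x_0+ke^{6\lambda}].$$

**Lemma 5.** *There is an overwhelming event in $\mathcal G$ on which the following hold, with $n$ ranging over integer times.*

- **(E1)** *In $\mathcal W_3$, during each interval $[n,n+1]$, every bond has at most $\lambda^3$ marks, and among any $\lambda^3$ consecutive bonds one has no mark.*
- **(E2)** *In $\mathcal W_3$, any $\lambda^3$ consecutive sites contain both colours at time $n$.*
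- **(E3)** *Any two consecutive particles in $\mathcal W_2$ at time $n$ occupy the two ends of a marked bond at some time in $(n,n+\lambda^9)$. The same holds for holes.*

Here particles and holes, unlike labels, keep their order.

*Proof.* (E1) follows from Poisson tail bounds and independence. (E2) follows from (2.2).

For (E3), consider the distance between the two particles, and count the desired mark as a step from $1$ to $0$. This distance decreases at rate $1$ and increases at rate at most $1$. By comparison with simple random walk, if it starts at most $\lambda^3$, it reaches $0$ within time $\lambda^6$ with probability at least $c$.

Hence the probability that $\lambda^3$ successive trials all start at distance at most $\lambda^3$ and all fail is at most $(1-c)^{\lambda^3}$. Under (E1) and (E2), every trial does start at such a distance. Take a union bound. The argument for holes is identical. ∎

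By (E1), whatever the coins are, a label in $\mathcal W_3$ moves at most $\lambda^3$ steps away from its starting point during each interval $[n,n+1]$. In particular, labels started in $\mathfrak B$ stay in $\mathcal W_1$ for time $L^4$.

The next lemma is Nash's argument. Compare [15] for degenerate time-dependent environments.

**Lemma 6.** *There is a deterministic $Q$ with $1\le Q\lesssim1$ such that, on the event of Lemma 5, for all $(t,x),(t',y)\in\mathcal W_1$ with $t\le t'$,*
$$\mathsf P(\text{the label at }(t,x)\text{ is at }y\text{ at time }t')\le Q(1+t'-t)^{-1/2}.$$

*Proof.* Suppose the label has colour 1; colour 0 is identical. Number the particles from left to right, and let $f$ be the $\mathsf P$-law of the number of the particle that carries the label.

The law $f$ changes only at a mark $e$ between two particles $n,n+1$. There $f(n)$ and $f(n+1)$ are replaced by their average. If $d_e=|f(n+1)-f(n)|$ just before $e$, then $\|f\|_2^2$ decreases by $d_e^2/2$.

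Consider a time block of length $\lambda^9$ with integer endpoints, and let $f$ be the law at its start. Every pair $n,n+1$ meeting the support of $f$ lies in $\mathcal W_2$. By (E3), its two values become equal at some time in the block. Therefore
$$|f(n+1)-f(n)|\le\sum_{e\text{ in the block involving }n\text{ or }n+1}d_e .$$
By (E1) this sum has $\lesssim1$ terms, and each $e$ occurs for at most three values of $n$. So $\|\nabla f\|_2^2\lesssim\sum_ed_e^2$.

Let $s_k$ be the value of $\|f\|_2^2$ after $k$ blocks. The Nash inequality $\|f\|_2^6\le4\|\nabla f\|_2^2\|f\|_1^4$ gives $s_k^3\lesssim s_k-s_{k+1}$. Hence $s_k\lesssim(1+k)^{-1/2}$. At the midpoint of $[t,t']$ we thus have $\|f\|_2\lesssim(1+t'-t)^{-1/4}$.

Each averaging operator is symmetric, so the same bound holds for the adjoint evolution from $(t',y)$ back to the midpoint. Cauchy–Schwarz completes the proof. ∎

### Loops

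Let $m=(s,x)$ be a mark, and put
$$\varepsilon_m=\eta_s(x+1)-\eta_s(x),$$
evaluated just after the mark. For $t\ge s$, let $w^-_t,w^+_t$ be the paths of the labels that are at $x,x+1$ at time $s$. Let $\zeta>s$ be the time of the next mark whose bond is occupied by both labels. The *loop* of $m$ is
$$\Lambda_m=\{(t,y):s\le t<\zeta,\ w_t^-\le y<w_t^+\}.$$
For $t>s$, define
$$N_m(dt,y)=d1_{\Lambda_m}(t,y)-\tfrac12\Delta1_{\Lambda_m}(t,y)\,dt .$$

These are martingales. When $w^+-w^-\ge2$, each endpoint moves in each direction at rate $1/2$, which gives the drift $\frac12\Delta1_{\Lambda_m}$. When $w^+-w^-=1$, the two inward moves are replaced by the disappearance of the loop at rate $1$, which gives the same drift.

Consequently the $\mathsf EN_m(\cdot,y)$ are $(\mathcal G_t)$-martingales. Each one jumps only at marks on its own bond $y$, and by at most
$$e_m(t,y)=\mathsf P\big(\zeta\ge t,\ \{w^-_{t-},w^+_{t-}\}\cap\{y,y+1\}\neq\emptyset\big).$$
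Put $S_m(u)=\mathsf P(\zeta>s+u)$.

**Lemma 7.** *There is an overwhelming event $\Omega_0\in\mathcal G$, contained in that of Lemma 5, on which for all marks $m=(s,x)\in\mathfrak B$ with $\varepsilon_m\ne0$ and all $0<u\le L^4$,*
$$S_m(u)+\sum_ye_m(s+u,y)\lesssim(1+u)^{-1/2},\qquad\sup_ye_m(s+u,y)\lesssim(1+u)^{-1}.$$

*Proof.* By (E1) and a union bound, it suffices to treat the $n$th mark of $\mathfrak B$ for a fixed $n\le\lambda^3L^3$. Its time is a stopping time. We drop the index $m$. The pathwise estimates below hold on the event of Lemma 5.

The Markov property at time $s+u/2$ and Lemma 6 give
$$\sum_ye(s+u,y)\le4S(u/2),\qquad\sup_ye(s+u,y)\le4Q\,S(u/2)(1+u/2)^{-1/2}. \tag{4.1}$$
So it is enough to bound $S$.

Consider the mean width
$$\Theta(u)=\mathsf E[w^+_{s+u}-w^-_{s+u};\ \zeta>s+u]=\sum_y\mathsf E1_\Lambda(s+u,y).$$
Since $\sum_y\Delta1_\Lambda=0$, the process $\Theta-1$ is a martingale controlled by $e$.

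The two labels move independently under $\mathsf P$. Splitting according to whether their distance exceeds $d$, and using Lemma 6 on $[s+u/2,s+u]$, we get
$$S(u)\le\Theta(u)/d+S(u/2)\,dQ(u/2)^{-1/2}.$$
With $d=(u/2)^{1/2}/(2Q)$, this yields
$$\sqrt u\,S(u)\le3Q\Theta(u)+2^{-1/2}\sqrt{u/2}\,S(u/2).$$
Iterating,
$$\sqrt u\,S(u)\le11Q\sup_{u'\le u}\Theta(u'). \tag{4.2}$$

Put $u_0=(\lambda^4Q^2)^4$ and $\Theta_0=1+2\lambda^3(u_0+2)\lesssim1$. By (E1), $\Theta(u)\le\Theta_0$ for $u\le\min(u_0,L^4)$. Let $\tau$ be the first $u$ with $\Theta(u)>2\Theta_0$, capped at $L^4$. For $u_0<u\le\tau$, (4.1) and (4.2) give
$$\sup_ye(s+u,y)\le CQ^2\Theta_0u^{-1},\qquad\sum_ye(s+u,y)^2\le CQ^3\Theta_0^2u^{-3/2}.$$

Apply (T2) from $u_0$ onward, with $z=\lambda^3$ and $\beta=CQ^2\Theta_0u_0^{-1/4}=C\lambda^{-4}\Theta_0$. Since $z\beta\le\Theta_0$, overwhelmingly $\Theta\le2\Theta_0$ on $[0,L^4]$. Now (4.2) and $S\le1$ give the claim. ∎

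## 5. Proof of Proposition 4

The bound $CpL/r$ is immediate from $\|Y_i\|_p\le Cp$. We must prove the bound $\lesssim L^{3/2}r^{-2}$.

### 5.1 The overlap of two loops

Let $U\in[1,L^4]$ be a power of $4$, to be chosen below. For a mark $m=(s,x)\in\mathfrak B$, define a signed measure $D_m$ and a vector $v_m$ by
$$D_m(f)=f(m)+\sum_y\int_{(s,s+U]}f(t,y)N_m(dt,y),\qquad v_m=\big(b_jD_m(\varphi_j)\big)_{j\in I}.$$
The measure $D_m$ is carried by the bonds adjacent to the two sides of the loop. Call $m$ *regular* if:

- **(R1)** $|w^\pm_t-w^\pm_{t'}|\le\lambda^4(1+|t-t'|)^{1/2}$ for all $t,t'\in[s,\zeta)\cap[s,s+U]$;
- **(R2)** $|D_m(f)|\le\lambda^4\ell\|f\|_\infty$ for every $\ell$-elementary $f$ with $\ell^2\le U$.

Both $D_m$ and regularity are determined by the set $\Lambda_m$.

Overwhelmingly, all marks in $\mathfrak B$ are regular. For (R1), apply (T2) to the random walks $w^\pm$ between integer values of $t-s$, and use (E1) in between. For (R2), it suffices to test the functions $1$ and $(y-j\ell)/\ell$ on each of the $e^{C\lambda}$ boxes meeting $\mathcal W_1$, where $j\ell$ is the left end of the box. The martingale $D_m(f)-f(m)$ is controlled by $\|f\|_\infty$ on at most four bonds for time $\ell^2$. So (T2) applies with $\beta=2\ell\|f\|_\infty$.

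Take two independent copies of the hidden coins, with the same $\mathcal G$. Primes refer to the second copy.

**Lemma 8.** *There is an absolute constant $a_1$ with the following property. Let $u\le U$ be a power of $4$, and put $\omega_u=\lambda^{a_1}\sqrt u/r^2$. On $\Omega_0$, for each $m\in\mathfrak B$ there is a variable $O_u\ge0$ with*
$$\mathsf E\otimes\mathsf E\,e^{O_u/\omega_u}\le2$$
*such that $|v_m\cdot v_m'|\le O_u$ whenever both copies are regular and satisfy $\min(\zeta-s,U)\le u$.*

*Proof.* We bound $\sum_jb_j^2|D_m(\varphi_j)D_m'(\varphi_j)|$ one scale $\ell=L_j$ at a time, using $b_j\le\ell/r$.

*Scales $\ell>\sqrt u$.* By (R1), each of the two measures charges $\lesssim1$ boxes of scale $\sqrt u$. The restriction of $\varphi_j$ to such a box is elementary, so (R2) gives $|D_m(\varphi_j)|\lesssim\ell^{-3/2}\sqrt u$. Only $\lesssim1$ indices of scale $\ell$ contribute. These scales therefore contribute
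$$\lesssim\sum_{\ell>\sqrt u}\frac u{r^2\ell}\lesssim\frac{\sqrt u}{r^2}.$$

*Scales $\ell\le\sqrt u$.* Here (R2) gives $|D_m(\varphi_j)|\lesssim\ell^{-1/2}$. So scale $\ell$ contributes $\lesssim\ell/r^2$ for each $\ell$-box charged by both measures.

By (R1), each measure charges $\lesssim1$ boxes in each time slab of length $\ell^2$. If both charge the same box in a slab starting after $s$, then two of their sides are within distance $\lambda^5\ell$ at the start of that slab. Hence the number of common boxes is $\lesssim1+\sum n_\ell(w,w')$. The sum is over the four choices of one side from each copy, and
$$n_\ell(w,w')=\#\{k:\ s<k\ell^2\le s+u,\ |w_{k\ell^2}-w'_{k\ell^2}|\le\lambda^5\ell\}.$$
In this definition the label paths are continued after their loops close.

Condition on $w'$. By Lemma 6, given the past of $w$, an index at least $d$ slabs later is counted with probability $\lesssim d^{-1/2}$. So the conditional expected number of remaining counts, including the present one, is always at most a deterministic $\mu\lesssim\sqrt u/\ell$. Ordering the indices in $n_\ell^k$ gives $\mathsf En_\ell^k\le k!\,\mu^k$ (Khasminskii's argument). Thus $\mathsf Ee^{n_\ell/(2\mu)}\le2$.

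Take
$$O_u=C\lambda^ar^{-2}\Big(\sqrt u+\sum_{\ell\le\sqrt u}\ \sum_{w,w'}\ell\,n_\ell(w,w')\Big).$$
There are $O(\lambda)$ terms, so convexity of the exponential proves the lemma. ∎

If $r^2<\lambda^{a_1+4}$, then $r\lesssim1$ and the bound $CpL/r$ already suffices. Otherwise, choose $U$ to be the largest power of $4$ with $\omega_U\le\lambda^{-4}$. Then
$$1\le U\le r^4\le L^4,\qquad U^{-1/2}\lesssim r^{-2}. \tag{5.1}$$

### 5.2 An exact identity

Let $F$ be a bounded measurable function of $(Y^r,\eta_0)$. At a heads mark on bond $x$, the jump of $h(\cdot,x)$ is $\varepsilon_m$. The tails marks form rate-$\frac12$ Poisson processes independent of $(\eta,Z)$, and at such a mark $\varepsilon_m=-\Delta h(m)$. Therefore
$$\mathbb E[Y_iF]=\mathbb E\Big[F\sum_m\varphi(m)\varepsilon_m\Big]. \tag{5.2}$$

Let $A^m$ be the event that $m$ is regular and $\zeta-s\le U$. On $A^m$, reverse the coins used at $m$ and at the mark that closes its loop. This exchanges the two labels during $[s,\zeta)$ and changes nothing else.

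Given the marks, $\Lambda_m$ depends only on the coins used strictly between times $s$ and $\zeta$. So the reversal is a measure-preserving involution of $A^m$ that fixes $\Lambda_m$. Its effect is
$$\varepsilon_m\mapsto-\varepsilon_m,\qquad h\mapsto h-\varepsilon_m1_{\Lambda_m},\qquad Y_j\mapsto Y_j-\varepsilon_mD_m(\varphi_j).$$

The resulting change in $Y^r$ is the same as that caused by the shift $Z\mapsto Z-\varepsilon_mv_m$. This shift has Gaussian density $1-\varepsilon_mv_m\cdot Z+\mathcal R_{-\varepsilon_mv_m}$. Averaging the original and the reversed expressions gives, conditionally on the marks,
$$\mathbb E[1_{A^m}\varepsilon_mF]=\tfrac12\,\mathbb E\big[1_{A^m}\big(\varepsilon_m^2\,v_m\cdot Z-\varepsilon_m\mathcal R_{-\varepsilon_mv_m}\big)F\big]. \tag{5.3}$$

Put $\psi=\sum_{j\in I}b_jZ_j\varphi_j$. Then $v_m\cdot Z=D_m(\psi)$ and $b_iZ_i=\langle\varphi,\psi\rangle_{\mathcal H}$. Since $F$ does not depend on the hidden coins, (5.2) and (5.3) imply
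$$\mathbb E[Y_i-b_iZ_i\mid Y^r,\eta_0]=\mathbb E[\Xi_1+\Xi_2+\Xi_3+\Xi_4\mid Y^r,\eta_0], \tag{5.4}$$
where
$$\begin{aligned}
\Xi_1&=\tfrac12\sum_m\varphi(m)\varepsilon_m^2\psi(m)-\langle\varphi,\psi\rangle_{\mathcal H},\\
\Xi_2&=\tfrac12\sum_m\varphi(m)\varepsilon_m^2\big(\mathsf ED_m(\psi)-\psi(m)\big),\\
\Xi_3&=-\tfrac12\sum_m\varphi(m)\varepsilon_m\,\mathsf E\big[1_{A^m}\mathcal R_{-\varepsilon_mv_m}\big],\\
\Xi_4&=\sum_m\varphi(m)\,\mathsf E\big[1_{(A^m)^c}\big(\varepsilon_m-\tfrac12\varepsilon_m^2\,v_m\cdot Z\big)\big].
\end{aligned}$$

### 5.3 The four terms

Write $V\prec\beta$ if $V=V'+V''$ with $\|V'\|_p\lesssim\beta$ and $\|V''\|_1\le Ce^{-c\lambda^3}$. Conditional expectation preserves this relation. We show that $\Xi_k\prec L^{3/2}r^{-2}$ for each $k$.

**Exceptional events.** The field $\psi$ is constant on $1$-boxes, and
$$\operatorname{Var}\psi(t,y)\le C\sum_{\ell>r}(\ell/r)^2\ell^{-3}\le Cr^{-3},$$
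where the sum is over dyadic $\ell$. So the event $\Omega_Z=\{\sup_{\mathcal W_1}|\psi|\le\lambda^2r^{-3/2}\}$ is overwhelming.

The total variation $\|D_m\|$ is at most $2+2U$ plus the number of jumps of $w^\pm$ in time $U$. Hence $\sum_{m\in\mathfrak B}\|D_m\|$ has $L^2$ norm at most $e^{C\lambda}$. Moreover $|v_m|\le Cr^{-3/2}\|D_m\|$, and $\mathbb E_Z|\mathcal R_v|\le2+|v|$, where $\mathbb E_Z$ integrates over $Z$.

By Cauchy–Schwarz, each of the following therefore has $L^1$ norm at most $Ce^{-c\lambda^3}$:

- every $\Xi_k$ restricted to the complement of $\Omega_0$;
- $\Xi_1$ and $\Xi_2$ restricted to the complement of $\Omega_Z$;
- the contribution of irregular marks to $\Xi_4$.

We discard these parts.

**The term $\Xi_1$.** Fix $Z$ in $\Omega_Z$, so that $\|\varphi\psi\|_\infty\lesssim(Lr)^{-3/2}$. The sum over marks has compensator
$$\frac12\int\sum_y(\varphi\psi)(t,y)\big(\eta_t(y)-\eta_t(y+1)\big)^2dt,$$
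whose mean is $\langle\varphi,\psi\rangle_{\mathcal H}$. By (T2), the compensated sum has $L^p$ norm $\lesssim L^{3/2}(Lr)^{-3/2}$.

By (T1), at each time the centred spatial sum has $L^p$ norm $\lesssim L^{1/2}(Lr)^{-3/2}$. Integrating over time $L^2$ gives
$$\Xi_1\prec Lr^{-3/2}\le L^{3/2}r^{-2}.$$

**The term $\Xi_2$.** For fixed $Z$, this is the terminal value of a $(\mathcal G_t)$-martingale controlled by $\|\varphi\|_\infty|\psi(t,y)|\,\bar e(t,y)$. Here $\bar e(t,y)$ is the sum of $e_m(t,y)$ over the marks $m=(s,x)\in\mathfrak B$ with $\varepsilon_m\ne0$ and $s<t\le s+U$.

On $\Omega_0$, the box has at most $\lambda^3L$ marks per unit time. Lemma 7 then gives
$$\sum_y\bar e(t_0+u,y)\lesssim\frac{L^3}{(L^2+u)^{1/2}},\qquad\sup_y\bar e(t_0+u,y)\lesssim\frac{L^3}{L^2+u}.$$
Thus $\int\sum_y\bar e^{\,2}dt\lesssim L^5$ and $\sup\bar e\lesssim L$. By (T2), overwhelmingly $|\Xi_2|\lesssim(Lr)^{-3/2}L^{5/2}$. Since $\|\Xi_2\|_2\le e^{C\lambda}$, we conclude that $\Xi_2\prec Lr^{-3/2}$.

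For the last two terms, fix the $\mathcal G$-data in $\Omega_0$. Then $\sum_m|\varphi(m)|\lesssim L^{3/2}$. So it suffices to show, for each $m$ with $\varepsilon_m\ne0$, that the corresponding $\mathsf E[\cdots]$ has $L^p(Z)$ norm $\lesssim r^{-2}$.

**The term $\Xi_3$.** Split $A^m$ into $O(\lambda)$ events $A_u$, for $u=1,4,\dots,U$. On $A_u$, the number $u$ is the smallest of these values with $\zeta-s\le u$. By Lemma 7, $\mathsf P(A_u)\lesssim u^{-1/2}$.

Put $\vartheta=O_u/\omega_u$. We have $(p-1)\omega_u\le\lambda^{-3}$ and $e^z-1-z\le z^2e^{|z|}$. So (T3) and Lemma 8 give
$$\begin{aligned}
\big\|\mathsf E[1_{A_u}\mathcal R_{-\varepsilon_mv_m}]\big\|^2_{L^p(Z)}
&\le\lambda^2\omega_u^2\ \mathsf E\otimes\mathsf E\big[1_{A_u}1_{A_u'}\vartheta^2e^{\vartheta/\lambda^3}\big]\\
&\le C\lambda^2\omega_u^2\big(\lambda^6\,\mathsf P(A_u)^2+e^{-\lambda^3/2}\big)\\
&\lesssim\omega_u^2/u\lesssim r^{-4}.
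\end{aligned}$$
In the second line we split according to whether $\vartheta\le\lambda^3$, and used $\mathsf E\otimes\mathsf E\,e^\vartheta\le2$. Summing over $u$ gives the required bound.

**The term $\Xi_4$.** Only the event $A_\infty=\{m\text{ is regular},\ \zeta-s>U\}$ remains. By Lemma 7 and (5.1),
$$\mathsf P(A_\infty)\lesssim U^{-1/2}\lesssim r^{-2}.$$
The variable $\mathsf E[1_{A_\infty}v_m]\cdot Z$ is Gaussian. By Lemma 8 with $u=U$, and the same splitting, its variance is at most
$$\mathsf E\otimes\mathsf E[1_{A_\infty}1_{A'_\infty}O_U]\le C\omega_U\big(\lambda^3\mathsf P(A_\infty)^2+e^{-\lambda^3/2}\big)\lesssim r^{-4}.$$

**Conclusion.** Let $V$ be the left side of (5.4), and put $\beta=L^{3/2}r^{-2}\ge e^{-\lambda}$. We have shown that $V\prec\beta$; write $V=V'+V''$ accordingly. We also know that $\|V\|_{2p}\le CpL$. Since $p\le\lambda$,
$$\|V\|_p\le\|V'\|_p+\beta+\|V\|_{2p}\,\mathbb P(|V''|>\beta)^{1/(2p)}\lesssim\beta+e^{C\lambda-c\lambda^2}\lesssim\beta .$$
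This proves Proposition 4, and so completes the proof of Theorem 2. ∎

## 6. Proof of Theorem 1

Now $\eta_0\sim\nu_\rho$, so $\kappa\equiv\chi$. We may assume that $T$ is large. In this section $x\lesssim y$ means $x\le C(\log T)^ay$, and "with high probability" means with probability at least $1-C/T$. The coupling does not depend on $T$.

### The current

Start with the coupling of Theorem 2. Apply the Komlós–Major–Tusnády theorem [12] on both half-lines. It couples $\eta_0$ with a two-sided Gaussian random walk $\Gamma_0$ of step variance $\chi$ such that, for all $n\ge2$ and $z\ge 0$,
$$\mathbb P\Big(\max_{|y|\le n}|h(0,y)+\rho y-\Gamma_0(y)|>C\log n+z\Big)\le Ce^{-cz}.$$
Sample $\Gamma_0$ conditionally independently of everything else given $\eta_0$. Then $\Gamma_0$ is independent of $W$.

With high probability, the initial error is at most $C\log(T+|y|)$ for every $y$. Hence, with high probability,
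$$|h(t,x)+\rho x-(P_t*\Gamma_0)(x)-G(t,x)|\lesssim1\qquad(t\le T,\ |x|\le T). \tag{6.1}$$

We next pass to the continuum. Let $q_u$ be the $N(0,u)$ density. Let $\tilde P_u$ be the function on $\mathbb R$ with Fourier transform $e^{-u(1-\cos k)}1_{|k|\le\pi}$. Both are set to zero for $u<0$. After enlarging the probability space, there is a white noise $\xi$ on $\mathbb R^2$ such that
$$(P_t*\Gamma_0)(x)+G(t,x)=\sqrt\chi\iint\big[\tilde P_{t-s}(z-x)-\tilde P_{-s}(z)\big]\xi(ds,dz). \tag{6.2}$$

To justify this, it suffices to check that the two sides have the same law as processes. By Plancherel's identity, the part $s>0$ has the law of $G$. The part $s<0$ is independent of it and equals $P_t$ applied to its value at $t=0$. That value vanishes at the origin, and its increments over distance $x$ have variance
$$\frac\chi{2\pi}\int_{-\pi}^\pi\frac{1-\cos kx}{1-\cos k}\,dk=\chi|x|,$$
so it has the law of $\Gamma_0$.

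Define the continuous Gaussian field
$$\Gamma(t,x)=\sqrt\chi\iint\big[q_{t-s}(z-x)-q_{-s}(z)\big]\xi(ds,dz).$$
With $N$ a standard normal variable, Plancherel's identity gives
$$\mathbb E\big(\Gamma(t,x)-\Gamma(t',x')\big)^2=\chi\,\mathbb E\big|x-x'+|t-t'|^{1/2}N\big|. \tag{6.3}$$
In particular, $B=\Gamma(\cdot,0)/\sigma_J$ is an fBM.

For $|k|\le\pi$ we have $|e^{-u(1-\cos k)}-e^{-uk^2/2}|\le Cuk^4e^{-cuk^2}$. Therefore
$$\int_0^\infty\|\tilde P_u-q_u\|_2^2\,du\le C\int_{|k|\le\pi}k^2dk+C\int_{|k|>\pi}k^{-2}dk<\infty .$$
So the difference between (6.2) and $\Gamma(t,x)$ has uniformly bounded variance.

Use Gaussian tail bounds at integer points and for oscillations over unit time intervals. Together with (6.1), they show that with high probability, for all $t,t'\le T$ and all integers $x,x'\in[-T,T]$,
$$|h(t,x)+\rho x-\Gamma(t,x)|\lesssim1, \tag{6.4}$$
$$|\Gamma(t,x)-\Gamma(t',x')|\lesssim1+|t-t'|^{1/4}+|x-x'|^{1/2}. \tag{6.5}$$
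Taking $x=0$ in (6.4) proves the claim for $J$.

### The tagged particle

Work on the event where (6.4) and (6.5) hold, and where $|\Gamma(n,x)|\le\rho|x|/2$ for all integers $0\le n\le T$ and $|x|\ge T$. This event has high probability.

Call an integer $x\in[-T,T]$ an *approximate root at time $t$* if $|\Gamma(t,x)-\rho x|\lesssim1$. If $x,x'$ are approximate roots at times $t,t'$, then (6.5) gives $|x-x'|\lesssim1+|t-t'|^{1/4}+|x-x'|^{1/2}$. Hence
$$|x-x'|\lesssim1+|t-t'|^{1/4}. \tag{6.6}$$
Since $h(t,-T)>0>h(t,T)$, it follows from (1.1) and (6.4) that $X(t)$ is an approximate root at time $t$.

The process $X$ need not be adapted to $\xi$, so we replace it by an adapted one. Put $R(s)=0$ for $s<0$. For $s\in[n,n+1)$ with $n\ge0$, let $R(s)$ be the smallest integer that minimizes $|\Gamma(n,x)-\rho x|$. Then $R(0)=0$. Comparison with $X(n)$ shows that $R(n)$ is an approximate root at time $n$, for $n\le T$.

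Shift the noise $\xi$ in space by $R(s)$ at time $s$. On each unit time slab the shift is determined by earlier slabs, so the result is again a white noise. Consequently
$$\sigma_JB'(t)=\sqrt\chi\iint\big[q_{t-s}(z-R(s))-q_{-s}(z)\big]\xi(ds,dz)$$
defines an fBM $B'$.

For fixed integers $n,x$,
$$\Gamma(n,x)-\sigma_JB'(n)=\sqrt\chi\int_{-\infty}^n\!\int\big[q_{n-s}(z-x)-q_{n-s}(z-R(s))\big]\xi(ds,dz).$$
This is the terminal value of a continuous martingale, whose quadratic variation is at most
$$C\int_0^\infty\min\big(u^{-1/2},\ |x-R(n-u)|^2u^{-3/2}\big)\,du .$$
On our event, if $x=R(n)$, then (6.6) gives $|x-R(n-u)|^2\lesssim1+\min(u,n)^{1/2}$. The quadratic variation is then $\lesssim1$.

Apply the bound $\mathbb P(|N_\infty|>z,\ \langle N\rangle_\infty\le v)\le2e^{-z^2/(2v)}$ for continuous martingales, and take a union bound over $n\le T$ and $|x|\le T$. With high probability,
$$|\Gamma(n,R(n))-\sigma_JB'(n)|\lesssim1\qquad\text{for all integers }0\le n\le T.$$
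With $n=\lfloor t\rfloor$, consecutive terms in the list
$$\rho X(t),\quad\rho R(n),\quad\Gamma(n,R(n)),\quad\sigma_JB'(n),\quad\sigma_JB'(t)$$
therefore differ by $\lesssim1$, uniformly in $t\le T$, with high probability. This proves the claim for $X$.

The almost sure statement follows from the Borel–Cantelli lemma along $T=2^k$. ∎

## 7. Proof of Theorem 3

**(i)** We compare the largest increments over short windows. Fix a small $\epsilon>0$. For a large integer $T$, put
$$u=(\epsilon\log T)^2,\qquad n=\lceil\epsilon^{3/5}\log T\rceil,$$
and take $\lfloor T/u\rfloor$ consecutive windows of length $u$.

The increments of $B$ over these windows have variance $\epsilon\log T$ and are negatively correlated. By Slepian's inequality, the probability that all of them are at most $\sqrt\epsilon\log T$ is bounded by $\Phi(\sqrt{\log T})^{\lfloor T/u\rfloor}$, where $\Phi$ is the standard normal distribution function. This is summable in $T$.

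Suppose $J$ increases by more than $2n$ in a given window. Then at least $n$ labels move from $(-\infty,-n]$ to $[1,\infty)$ during that window. The probability that specified labels all end in a given set is at most the product of their individual probabilities [14, Lemma VIII.4.12]. So this event has probability at most $\mu^n/n!\le(e\mu/n)^n$, where $\mu$ is the expected number of such labels.

Chernoff's bound with parameter $n/u\le1$ gives
$$\mu\le(2u/n)\,e^{-0.4\,n^2/u}.$$
Since $n^2/u\ge\epsilon^{-4/5}$, for small $\epsilon$ the probability is at most $\exp(-0.4\,\epsilon^{-1/5}\log T)\le T^{-3}$. This remains summable after a union bound over the windows.

By Borel–Cantelli, in any coupling and for all large $T$,
$$2\sup_{t\le T}|J(t)-\sigma_JB(t)|\ge\sigma_J\sqrt\epsilon\log T-2n .$$
For small $\epsilon$, the right side is at least $c\log T$.

**(ii)** Use the coupling of Section 6. By (1.1) and (6.4), with probability tending to one,
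$$\rho X(t)-J(t)=\Gamma(t,X(t))-\Gamma(t,0)+O((\log t)^a).$$
By (6.4)–(6.6), $t^{-1/4}\big(X(t)-\Gamma(t,0)/\rho\big)\to0$ in probability. The variable $t^{-1/4}\Gamma(t,0)/\rho$ has law $N(0,\sigma_X^2)$.

By (6.3),
$$\beta_t(y)=t^{-1/8}\big(\Gamma(t,t^{1/4}y)-\Gamma(t,0)\big)$$
is a two-sided Brownian motion with variance parameter $\chi$. The same formula gives
$$\big|\operatorname{Cov}\big(\Gamma(t,0),\Gamma(t,x)-\Gamma(t,0)\big)\big|\le\chi|x|.$$
So the covariance of $\beta_t(y)$ with $t^{-1/4}\Gamma(t,0)$ is $O(|y|t^{-1/8})$.

Hence $(\beta_t,t^{-1/4}X(t))$ converges in law in $C(\mathbb R)\times\mathbb R$ to an independent pair. Evaluating the first component at the second proves (ii). ∎
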